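\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title[Volumes of modular links]{Volumes of modular links and class numbers of real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Cu}{\mathcal{C}}
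\newcommand{\Ge}{\mathcal{P}}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\GL}{\mathrm{GL}_2}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\begin{abstract}
The closed geodesics of discriminant $d$ on the modular surface form a link in the complement of the trefoil knot.
We prove that its hyperbolic volume is comparable to its length $2\sqrt d\,L(1,\chi_d)$, as observed numerically by Brandts, Pinsky and Silberman, for every fundamental discriminant $d>0$ without a Siegel zero.
This leaves out $O(\log\log D)$ discriminants up to~$D$.
The result is a case of an unconditional lower bound that holds for every sublink.
\end{abstract}

\maketitle

\section{Introduction}
\label{S:Introduction}

For $r\ge7$ an integer or $r=\infty$, let $G_r\subset\PSL(\R)$ be the Fuchsian group of the triangle with angles $\frac\pi2,\frac\pi3,\frac\pi r$, and let $X_r=G_r\backslash\PSL(\R)$ be the unit tangent bundle of the corresponding orbifold, with its geodesic flow.
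The group $G_\infty$ is $\PSL(\Z)$, and $X_\infty$ is the complement of a trefoil knot.
A finite union of periodic orbits in $X_\infty$ is called a \emph{modular link}.
Ghys showed that modular links are carried by the Lorenz template~\cite{Ghys}.
For $r$ finite, $X_r$ is a Dehn filling of~$X_\infty$, and Dehornoy and Pinsky described the Lorenz-like template that carries its periodic orbits~\cite{DP}.

Templates give the isotopy class of every collection $\Gamma$ of periodic orbits, but they do not say how complicated this link is.
The complement of $\Gamma$ is hyperbolic (see \cite{FH,BrPS}), so the natural measure of complexity is its volume, which we denote by~$\Vol(\Gamma)$.
Bergeron, Pinsky and Silberman proved that the volume of a modular link is at most a constant times its length~$\ell(\Gamma)$~\cite{BePS}.
There is no converse in general, since some arbitrarily long modular knots have bounded volume.

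The goal of this paper is to prove a converse for the links that come from arithmetic.
Let $d>0$ be a fundamental discriminant and $\chi_d$ its quadratic character.
Let $h_d$ be the narrow class number of $\Q(\sqrt d)$ and $\varepsilon_d>1$ the fundamental totally positive unit.
The integral binary quadratic forms of discriminant $d$ define a modular link~$\Gamma_d$, which has $h_d$ components of length $2\log\varepsilon_d$.
By the class number formula, its total length is
\[
\ell_d=2h_d\log\varepsilon_d=2\sqrt d\,L(1,\chi_d).
\]
These are the links whose equidistribution was proved by Duke~\cite{Duke}.
Brandts, Pinsky and Silberman computed $\Vol(\Gamma_d)$ for about six hundred fields and found that it grows linearly with~$\ell_d$~\cite{BrPS}.
Denote by $\beta_d$ the largest real zero of $L(s,\chi_d)$ and set
\[
\theta_d=\min\{1,(1-\beta_d)\log d\}.
\]
This number is small only if $L(s,\chi_d)$ has a Siegel zero.

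\begin{introtheorem}
\label{T:Main}
There is an absolute constant $c>0$ such that, for every fundamental discriminant $d>0$ and every sublink $\Gamma$ of $\Gamma_d$ with $k\ge1$ components,
\[
\Vol(\Gamma)\ \ge\ c\,\frac{\ell(\Gamma)}{\log\big(2h_d/(k\theta_d)\big)}.
\]
\end{introtheorem}

\begin{introcorollary}
\label{C:Linear}
There are absolute constants $c,C>0$ such that
\[
c\,\sqrt d\,L(1,\chi_d)\ \le\ \Vol(\Gamma_d)\ \le\ C\,\sqrt d\,L(1,\chi_d)
\]
for all fundamental discriminants $d>0$ outside a set that has $O(\log\log D)$ elements up to~$D$.
This set is empty under the Generalized Riemann Hypothesis.
Outside it, every component $\gamma$ of $\Gamma_d$ satisfies
$c\log\varepsilon_d/\log(2h_d)\le\Vol(\gamma)\le C\log\varepsilon_d$.
Without any exception, one has $\Vol(\Gamma_d)=d^{1/2+o(1)}$.
\end{introcorollary}

The denominator in Theorem~\ref{T:Main} cannot be dropped.
Indeed, the knots coded by the words $x^ny$ have bounded volume~\cite[Example~5.1]{BrPS}.
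When their discriminant $d=n(n+4)$ is fundamental, their length and $\log h_d$ are both comparable to~$\log d$, so that Theorem~\ref{T:Main} is sharp for them.
On the other hand, we only determine the order of magnitude of $\Vol(\Gamma_d)$.
We do not prove that $\Vol(\Gamma_d)/\ell_d$ has a limit, as the data of~\cite{BrPS} suggest.

Previous lower bounds are of a different kind.
Those of Rodr\'iguez-Migueles~\cite{RM} and of Hui, Ibarra and Rodr\'iguez-Migueles~\cite{HIR} are expressed in terms of combinatorial data of the geodesics.
Cremaschi, Krifka, Mart\'inez-Granado and Vargas Pallete~\cite{CKMV} obtained a sublinear bound for certain random geodesics, and asked for a lower bound for~$\Gamma_d$.
The difficulty is that the volume depends on the relative position of neighbouring strands.
These lie at distance about $\ell_d^{-1/2}$ from each other, far below the scales at which equidistribution is known.
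In fact we make no use of Duke's theorem.

The idea of the proof is that very little needs to be known at this scale.
Roughly speaking, we call a point of a link \emph{$(\rho,K)$-regular} if no other strand passes within distance~$\rho/K$, while some strand passes within distance $K\rho$ in each of the four quadrants cut out by the stable and unstable directions.
The geometric half of the argument is the following statement, which involves no arithmetic (see Section~\ref{S:Regular} for the definitions).

\begin{introtheorem}
\label{T:Regular}
Let $\Gamma$ be a finite union of periodic orbits in $X_r$, with $7\le r\le\infty$.
If $\Gamma$ contains $N$ points that are $(\rho,K)$-regular and $t$-separated, then
\[
\Vol(\Gamma)\ \ge\ 10^{-8}\,\frac{N}{1+(\log K)/t}.
\]
\end{introtheorem}

We prove it by assembling the area forms of the cusps into a bounded $3$-cocycle.
This uses the projection axioms of Bestvina, Bromberg, Fujiwara and Sisto~\cite{BBF,BBFS}, in the spirit of the extension of quasi-cocycles by Frigerio, Pozzetti and Sisto~\cite{FPS}.
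The size of the cusps of a fibered manifold was estimated by Futer and Schleimer~\cite{FS}, with constants that depend on the fiber; for us it is essential that the constants are absolute.

The arithmetic half is an upper bound of the right order for the number of close pairs of strands of~$\Gamma_d$.
It is a form of Linnik's basic lemma (see~\cite{ELMV}) without the factor~$d^{\epsilon}$.
We remove that factor by the method of Erd\H{o}s and Shiu~\cite{Shiu}, as Bourgain, Rudnick and Sarnak did, by a related sieve bound, for lattice points on the sphere~\cite{BRS}.
A packing argument then shows that many points are regular.

The plan is as follows.
In Section~\ref{S:Tori} we bound from below the volume of a pseudo-Anosov mapping torus.
We deduce Theorem~\ref{T:Regular} in Section~\ref{S:Regular}, first for the compact orbifolds and then for the modular one.
In Section~\ref{S:Pairs} we count close pairs, and in Section~\ref{S:Proof} we prove Theorem~\ref{T:Main}.
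Section~\ref{S:Questions} contains some questions.

Throughout, the constants implied by $\ll$, $\asymp$ and $O(\cdot)$ are absolute.
We denote by $\|M\|$ the simplicial volume of a $3$-manifold, relative to its boundary tori.
We use that it does not increase under Dehn filling, and that a hyperbolic manifold has volume $v_3\|M\|$, with $v_3=1.01\ldots$~\cite[\S6.5]{Thurston}.


\section{Volumes of pseudo-Anosov mapping tori}
\label{S:Tori}

In this section, $M$ is the mapping torus of a pseudo-Anosov homeomorphism of a punctured oriented surface, all of whose singularities are at the punctures.
Our goal (Proposition~\ref{P:Charts}) is to bound $\|M\|$ from below by a combinatorial area of the cusps.

\subsection{Steps and charts}

Let $L$ be the metric completion of the universal cover of the surface, for the flat metric in which the invariant foliations are horizontal and vertical.
It is a $\mathrm{CAT}(0)$ space, on which $\pi_1(M)$ acts by affine maps.
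The added points have infinite cone angle.
We call them \emph{cusps} and denote their set by~$\Cu$.
They correspond to the boundary planes of the universal cover of~$M$.

By a \emph{segment} we mean a straight segment with no cusp in its interior.
A segment that joins two cusps is neither horizontal nor vertical, and it cuts $L$ into two convex parts.
A \emph{rectangle} is an embedded Euclidean rectangle with horizontal and vertical sides and no cusp in its interior.
Two cusps are \emph{adjacent} if they are opposite corners of a rectangle.
Agol's veering triangulation~\cite{Agol}, as described by Gu\'eritaud~\cite{Gueritaud}, is an ideal triangulation of $M$ such that the four vertices of every lifted tetrahedron are pairwise adjacent.

The horizontal and vertical rays issued from a cusp $q$ are its \emph{prongs}.
They cut $L$ into a bi-infinite sequence of \emph{quadrants}.
In a given quadrant we use the coordinates $x,y\ge0$ along the two prongs.
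The cusps of this quadrant that are adjacent to $q$ form a staircase $(x_i,y_i)_{i\in\Z}$, where $x_i$ increases from $0$ to~$\infty$, $y_i$ decreases from $\infty$ to~$0$, and $[0,x_{i+1}]\times[0,y_i]$ is a rectangle~\cite{Gueritaud}.

\begin{definition}
\label{D:Step}
The segment that joins $(x_i,y_i)$ to $(x_{i+1},y_{i+1})$ is a \emph{step} at~$q$.
Its \emph{shadows} are the intervals $[x_i,x_{i+1}]$ and $[y_{i+1},y_i]$ of the two prongs.
Two steps at $q$ are \emph{neighbours} if they have intersecting shadows on some prong.
\end{definition}

Thus two steps in the same quadrant are neighbours if and only if they are equal or consecutive.

\begin{definition}
\label{D:Chart}
A \emph{chart} at $q$ is a map $\varphi$ from the set of steps at $q$ to $\R^2$ such that neighbours have images at distance at most~$1$, and which is equivariant for some action by translations of the stabilizer $\Z^2$ of~$q$.
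Its \emph{area} is the area of the parallelogram spanned by the translation vectors of a basis of this stabilizer.
\end{definition}

\begin{proposition}
\label{P:Charts}
Choose a cusp in every $\pi_1(M)$-orbit and a chart at each of these cusps.
If $\mathcal A$ is the sum of the areas of these charts, then $\|M\|\ge10^{-6}\mathcal A$.
\end{proposition}

For the rest of the section we fix such charts.
Transporting them by $\pi_1(M)$ gives a chart $\varphi_q$ at every cusp, well defined up to translation.

\subsection{Projections}

Every step $f$ at $q$ cuts off a closed part $H_f$ of $L$ that does not contain~$q$.
We say that $f$ is \emph{a step of} the points of~$H_f$.
The complement $V_q$ of all the sets $H_f$ is the region below the staircases, and $q$ is its only cusp.
A point outside $V_q$ has exactly one step, except that a cusp adjacent to $q$ has two consecutive ones.
By convexity, a segment that enters some $H_f$ from $V_q$ does not leave it.

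For a cusp $a\neq q$, we set $\pi_q(a)=\varphi_q(f)$, where $f$ is the step of~$a$; if there are two, we take the one with larger~$x$.
We write $D_q(a,b)=|\pi_q(a)-\pi_q(b)|$.

\begin{lemma}
\label{L:Leaf}
If two points outside $V_q$ are joined by a horizontal or vertical segment, then they have steps that are neighbours.
\end{lemma}

\begin{proof}
If the segment avoids~$V_q$, it lies in a single~$H_f$.
Otherwise it crosses $V_q$ along a chord whose ends lie on steps of the two points.
This chord crosses a prong of~$q$, at a point that belongs to the shadows of both steps.
\end{proof}

\begin{lemma}
\label{L:Adjacent}
If $a,b\ne q$ are adjacent, then they have steps at $q$ that are neighbours.
In particular $D_q(a,b)\le3$.
\end{lemma}

\begin{proof}
We may assume that the segment $[a,b]$ crosses $V_q$ along a chord $[z,z']$, with $z$ on a step of $a$ and $z'$ on a step of~$b$.
This chord is the diagonal of a rectangle $R$ that does not contain~$q$.

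Say that a side of $R$ issued from $z$ is \emph{outgoing} if $x$ or $y$ increases along it, in the coordinates of the quadrant of~$z$.
An outgoing side lies in $H_f$ for a step $f$ of~$a$.
Its other end is not a cusp, and is joined to $z'$ by a side of~$R$, so Lemma~\ref{L:Leaf} gives the result.
The same holds if there is an outgoing side at~$z'$.

If there is no outgoing side at all, then $|x|$ and $|y|$ both decrease at the beginning of the chord and both increase at its end.
So the chord crosses two consecutive prongs of~$q$, and $R$ contains~$q$, a contradiction.
\end{proof}

The next lemma is the analogue of Behrstock's inequality~\cite{Behrstock}.
We set $\xi=6$.

\begin{lemma}
\label{L:Behrstock}
For distinct cusps $q,r,a$, one has $D_q(r,a)\le\xi$ or $D_r(q,a)\le\xi$.
\end{lemma}

\begin{proof}
Let $f=[c,c']$ be the step at $q$ that defines $\pi_q(a)$.
If $r$ lies in~$H_f$, then $D_q(r,a)\le1$.
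If it does not, but a prong of $r$ meets~$f$, then $D_q(r,a)\le2$ by Lemma~\ref{L:Leaf}.

In the remaining case, $H_f$ lies in a single quadrant of~$r$.
Since $c$ and $c'$ are adjacent, they have steps $k,k'$ at $r$ that are equal or consecutive, by Lemma~\ref{L:Adjacent}.
Let $e,e'$ be the segments from $r$ to the two ends of $k\cup k'$.
The closed part of $L$ between $e$ and $e'$ is convex, so it contains~$f$.
The segments $e,e'$ start outside $H_f$ and do not cross~$f$, so this part contains all of~$H_f$.
Therefore $k$ or $k'$ is a step of $a$ at~$r$, and $D_r(c,a)\le3$.
As $q$ and $c$ are adjacent, we also have $D_r(q,c)\le3$.
\end{proof}

If $D_r(q,a)$ is large, then $r$ and $a$ have nearby projections to~$q$.
Following an idea of~\cite{BBFS}, we now perturb the projections so that they become equal.
Let $\sim_q$ be the equivalence relation on $\Cu\setminus\{q\}$ generated by the \emph{links} between $a$ and $r$ for which $D_r(q,a)>6\xi$.

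\begin{lemma}
\label{L:Classes}
If $a\sim_qb$, then $D_q(a,b)\le2\xi$.
\end{lemma}

\begin{proof}
Write $a\succ r$ when $D_r(q,a)>3\xi$.
We first show by induction that $r_0\succ\dots\succ r_k$ implies $r_k\neq r_0$ and $D_{r_k}(q,r_0)>2\xi$.
Let $k\ge2$.
Lemma~\ref{L:Behrstock} gives $D_{r_{k-1}}(q,r_k)\le\xi$, while $D_{r_{k-1}}(q,r_0)>2\xi$.
So $r_k\ne r_0$ and $D_{r_{k-1}}(r_k,r_0)>\xi$.
Hence $D_{r_k}(r_{k-1},r_0)\le\xi$, and $D_{r_k}(q,r_0)>2\xi$.
In particular $\succ$ has no cycle.

We claim that every finite set $F$ that is connected by links has a \emph{root}, that is, an element $r$ with $D_r(q,b)>4\xi$ for all $b$ in $F\setminus\{r\}$.
Choose $r$ in $F$ such that $D_s(q,r)\le3\xi$ for all other $s$ in~$F$.
Let $F'$ be a component of $F\setminus\{r\}$.
By induction it has a root~$s$.
For $b$ in $F'\setminus\{s\}$ we have $D_s(r,b)>\xi$, hence $D_r(s,b)\le\xi$.
So $F'$ has diameter at most $2\xi$ for~$D_r$.
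Some $a$ in $F'$ is linked to~$r$, and by the choice of $r$ this means $D_r(q,a)>6\xi$.
Thus $D_r(q,b)>4\xi$ for all $b$ in~$F'$, which proves the claim.

By Lemma~\ref{L:Behrstock}, all elements of $F$ are within distance $\xi$ of the root for~$D_q$.
\end{proof}

We define $\bar\pi_q(a)$ as the center of the smallest disc that contains the image under $\pi_q$ of the class of~$a$.
It is within distance $2\xi$ of~$\pi_q(a)$, and $\bar\pi_q$ is equivariant for the same translations as~$\pi_q$.

\subsection{A bounded cocycle}

For cusps $a,b,c$ different from~$q$, let $\alpha_q(a,b,c)$ be the signed area of the triangle $\bar\pi_q(a)\bar\pi_q(b)\bar\pi_q(c)$ if its diameter is at most~$18\xi$, and $0$ otherwise.
We also set $\alpha_q(a,b,c)=0$ if one of $a,b,c$ is~$q$.
This is an alternating $2$-cochain on~$\Cu$, bounded by $(18\xi)^2/2$.
We denote its coboundary by~$\delta\alpha_q$.

\begin{lemma}
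\label{L:Sixteen}
For every quadruple of cusps, there are at most $16$ cusps $q$ such that $\delta\alpha_q$ does not vanish on it.
\end{lemma}

\begin{proof}
Let $q$ be such a cusp, not in the quadruple.
The four images under $\bar\pi_q$ are distinct, because $\delta\alpha_q$ is alternating.
Their diameter exceeds~$18\xi$, because signed area is a cocycle.
So the four cusps lie in distinct classes of~$\sim_q$, and two of them satisfy $D_q(a,b)>14\xi$.
It is enough to show that each of the six pairs $\{a,b\}$ arises in this way for at most two cusps~$q$.

Let $q,r$ be two such cusps.
Write $q<r$ if $D_r(q,a)\le\xi$.
By Lemma~\ref{L:Behrstock}, we have $q<r$ or $r<q$.
Moreover $q<r$ implies successively $D_r(q,b)>13\xi$, $D_q(r,b)\le\xi$, and $D_q(r,a)>13\xi$.

If there were three such cusps, we could name them so that $q<r$ and $r<s$.
Then $D_r(q,a)\le\xi$ and $D_r(s,b)\le\xi$, so $D_r(q,s)>12\xi$.
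Let $c$ be a third cusp of the quadruple.
Either $D_r(q,c)>6\xi$, and then $c\sim_qr\sim_qb$, or $D_r(s,c)>6\xi$, and then $c\sim_sr\sim_sa$.
Both are impossible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Charts}]
By Lemma~\ref{L:Sixteen}, $W=\sum_q\delta\alpha_q$ is a $\pi_1(M)$-invariant alternating $3$-cocycle on~$\Cu$, bounded by $16\cdot4\cdot(18\xi)^2/2<10^6$.

View $M$ as a compact manifold with boundary.
Choose an equivariant map from its universal cover to $\Cu$ that sends every boundary plane to the corresponding cusp.
Applying $W$ to the vertices of singular simplices gives a cocycle on $(M,\partial M)$, whose class does not depend on the choice.
Its value on the fundamental class is at most $10^6\|M\|$.
We compute this value on a subdivision of the truncated veering tetrahedra, sending every vertex to a cusp of the smallest ideal cell that contains it.
We get the sum of the values of $W$ on the oriented tetrahedra of~$M$.

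Let $T$ be a lifted tetrahedron.
By Lemma~\ref{L:Adjacent}, the images under $\bar\pi_q$ of its vertices other than $q$ have diameter at most $3+4\xi<18\xi$.
So $\delta\alpha_q(T)$ vanishes if $q$ is not a vertex of~$T$.
If $q$ is a vertex, it is the signed area of the image of the corresponding triangle of the link of~$q$.
Summing over the triangles of a boundary torus, we obtain the determinant of the translation vectors of an oriented basis of the stabilizer of~$q$.
This is the area of the chart up to sign, and we make the sign positive by composing the chart with a reflection if needed.
The total is then~$\mathcal A$.
\end{proof}


\section{Regular points of geodesic links}
\label{S:Regular}

We now apply Proposition~\ref{P:Charts} to geodesic flows.
An oriented geodesic of the upper half-plane is written as the pair $(x,y)$ of its forward and backward endpoints.
An element $g$ of $\PSL(\R)$ is a unit vector tangent to the geodesic $(g(\infty),g(0))$.
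We say that the geodesic $(g(1/u),g(s))$ has \emph{$g$-coordinates} $(u,s)$; these always satisfy $us\ne1$.
If $g$ is pushed by the flow during a time~$\tau$, the coordinates become $(e^\tau u,e^{-\tau}s)$.

Let $\Gamma$ be a finite union of periodic orbits in~$X_r$, and let $\Ge$ be the set of oriented geodesics that lift it.
Since $G_r$ is discrete, two distinct elements of $\Ge$ have distinct forward endpoints and distinct backward endpoints.

\begin{definition}
\label{D:Regular}
Let $K\ge2$ and $0<\rho<K$.
A point of~$\Gamma$, with lift~$g$, is \emph{$(\rho,K)$-regular} if, in $g$-coordinates,
\begin{enumerate}
\item[(i)] the square $|u|,|s|\le\rho/K$ contains no element of $\Ge$ other than~$(0,0)$;
\item[(ii)] each of the four open squares $0<\pm u<K\rho$, $0<\pm s<K\rho$ contains an element of~$\Ge$ or meets the hyperbola $us=1$.
\end{enumerate}
A finite subset of $\Gamma$ is \emph{$t$-separated} if the flow takes a time at least $t$ between two visits to it.
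\end{definition}

\subsection{The compact orbifolds}

\begin{proof}[Proof of Theorem~\ref{T:Regular} for $r$ finite]
The geodesic flow on a hyperbolic sphere with three cone points is left-handed~\cite{Dehornoy}.
Hence every finite union of its periodic orbits bounds a Birkhoff section~\cite{GhysLeft}.
The first-return map is pseudo-Anosov, with singularities only at the boundary~\cite{Fried}.
So Section~\ref{S:Tori} applies to $M=X_r\setminus\Gamma$.

The plane $L\setminus\Cu$ is the space of orbits of the flow in the universal cover of~$M$.
It is therefore the universal cover of the space of oriented geodesics not in~$\Ge$, and its two foliations are given by the two endpoints.
A cusp $q$ lies over an element of~$\Ge$, and we fix a vector $g$ tangent to this geodesic.
The prongs of $q$ project to the four half-axes of the $g$-coordinates.
A rectangle with a corner at $q$ projects to a coordinate rectangle that avoids the hyperbola $us=1$ and has no element of $\Ge$ in its interior.
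From now on we parametrize the prongs by $|u|$ and~$|s|$, which we simply write $u$ and~$s$.

Let $\gamma$ be the component of $\Gamma$ that corresponds to~$q$, and let $N_\gamma$ be the number of the given points that lie on~$\gamma$.
Let $\mathcal T\subset\R$ be the set of times at which the orbit of $g$ visits them.
Let $\Lambda$ be a counting function for~$\mathcal T$, so that $\Lambda$ is non-decreasing and $\Lambda(\tau+\ell(\gamma))=\Lambda(\tau)+N_\gamma$.
Set
\[
A(u)=\log(\rho/u),\qquad B(s)=\log(s/\rho),\qquad m=2\big(1+(\log K)/t\big).
\]
We claim that if $[0,u]\times[0,s]$ is a rectangle at $q$ that contains a second cusp, then
\begin{equation}
\label{E:Balanced}
|\Lambda(A(u))-\Lambda(B(s))|\le m.
\end{equation}
Indeed, at time $\tau$ its sides have lengths $\rho e^{\tau-A(u)}$ and $\rho e^{B(s)-\tau}$.
Suppose that $\tau$ lies between $A(u)$ and~$B(s)$, at distance at least $\log K$ from both.
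Then the two lengths are both at most~$\rho/K$, so that (i) fails at time~$\tau$, or both at least~$K\rho$, so that (ii) fails.
Hence $\tau$ is not in~$\mathcal T$.
As $\mathcal T$ is $t$-separated, the claim follows.

For a step $f$ with ends $(u_i,s_i)$ and $(u_{i+1},s_{i+1})$, set $h(f)=\Lambda(A(u_{i+1}))$.
Apply~\eqref{E:Balanced} to the corners $(u_i,s_i)$, $(u_{i+1},s_i)$ and $(u_{i+1},s_{i+1})$.
We find that $\Lambda\circ A$ and $\Lambda\circ B$ stay within $2m$ of $h(f)$ on the respective shadows of~$f$.
So the values of $h$ on two neighbours differ by at most~$4m$.

Number the quadrants of $q$ consecutively, and let $j(f)\in\Z$ be the number of the quadrant of~$f$.
The meridian of $\gamma$ translates $(j,h)$ by $(\pm4,0)$.
A longitude translates $j$ by some integer and $h$ by~$\pm N_\gamma$.
Therefore $\varphi=(j/2,h/8m)$ is a chart of area $N_\gamma/4m$.
Proposition~\ref{P:Charts} gives
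\begin{equation}
\label{E:Finite}
\|X_r\setminus\Gamma\|\ge10^{-6}\,\frac{N}{8\big(1+(\log K)/t\big)}.\qedhere
\end{equation}
\end{proof}

\subsection{The modular orbifold}

\begin{proof}[Proof of Theorem~\ref{T:Regular} for $r=\infty$]
When $r$ tends to infinity, the triangle with angles $\frac\pi2,\frac\pi3,\frac\pi r$ converges to the one with an ideal vertex.
Remove from the modular orbifold a small neighbourhood of its cusp, far from~$\Gamma$.
What remains is identified with the complement of a disc around the cone point of order~$r$, in such a way that the metrics converge smoothly.
This presents $X_r$ as a Dehn filling of~$X_\infty$, as in~\cite[Proposition~2.4]{DP}.

The orbits of $\Gamma$ are hyperbolic, so they persist: for $r$ large there is a union $\Gamma^r$ of periodic orbits in $X_r$ that converges to $\Gamma$ in the $C^1$ topology.
In particular $X_r\setminus\Gamma^r$ is a Dehn filling of $X_\infty\setminus\Gamma$.

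Condition (i) says that the lift of the link meets a compact transverse disc only at its center.
Condition (ii) asks for finitely many transverse intersections with open discs.
Both are open conditions.
So, for $r$ large, $\Gamma^r$ contains $N$ points that are $(\rho,K)$-regular and $t/2$-separated.
We conclude by~\eqref{E:Finite}, since $\Vol(\Gamma)\ge\|X_\infty\setminus\Gamma\|\ge\|X_r\setminus\Gamma^r\|$.
\end{proof}


\section{Close pairs of geodesics}
\label{S:Pairs}

From now on $d$ is a positive fundamental discriminant, and we write $\chi$ and $\theta$ for $\chi_d$ and~$\theta_d$.
The form $Q=[a,b,c]$ of discriminant $d$ defines the geodesic $(x,y)$ with $x,y=(-b\pm\sqrt d)/2a$.
These geodesics are the lifts of~$\Gamma_d$.
For two such forms, a direct computation gives
\begin{equation}
\label{E:Cross}
n(Q,Q'):=\frac{d-bb'+2ac'+2a'c}2=d\,\frac{(x-x')(y-y')}{(x-y)(x'-y')}=-d\,\frac{us}{1-us},
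\end{equation}
where $(u,s)$ are the coordinates of the second geodesic with respect to any vector tangent to the first.
This number is an integer, and it vanishes only for $Q=Q'$.
Let $N(n)$ be the number of $\SL(\Z)$-orbits of pairs with $n(Q,Q')=n$, and set
\[
S(y)=\sum_{0<|n|\le y}N(n),\qquad \Pi=\prod_{p\le d}\Big(1+\frac{\chi(p)}p\Big).
\]
The goal of this section is the following estimate.

\begin{proposition}
\label{P:Pairs}
For $0<y\le d/2$, one has $S(y)\ll(y+d^{1/3})\,\Pi^2$.
\end{proposition}

We shall use it together with
\begin{equation}
\label{E:Pi}
\frac1{\log d}\ll\Pi\ll\log d,\qquad \Pi\ll\frac{L(1,\chi)}{\theta}=\frac{\ell_d}{2\theta\sqrt d}.
\end{equation}
The first two bounds follow from Mertens' theorem.
For the last one, recall that $\frac{L'}L(s,\chi)\le\frac1{s-\beta_d}+O(\log d)$ for $1\le s\le1+1/\log d$~\cite[Theorem~11.4]{MV}.
Integrating gives $L(1+1/\log d,\chi)\ll L(1,\chi)/\theta$, and the left-hand side is~$\asymp\Pi$.

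\subsection{Local densities}

Write $m=n(d-n)$ and let $v_p$ be the $p$-adic valuation of~$m$.
We set $w_2(n)=1+v_2$.
For $p$ odd, we set $w_p(n)=0$ if the Hilbert symbol $(d,-m)_p$ is~$-1$, and otherwise
\[
w_p(n)=\begin{cases}1+v_p&\text{if }\chi(p)=1,\\ 1&\text{if }\chi(p)=-1,\\ \min\{2,1+v_p\}&\text{if }p\mid d.\end{cases}
\]
Note that $w_p(n)=1$ if $p\nmid m$; when $p$ is odd and divides~$d$, this is because $-m\equiv n^2\pmod p$.
The next lemma is a classical count, of which we only need the upper bound.

\begin{lemma}
\label{L:Local}
For $0<|n|\le d/2$, one has $N(n)\le2\prod_pw_p(n)$.
\end{lemma}

\begin{proof}
To a form we attach the matrix $A=\left(\begin{smallmatrix}b&2c\\-2a&-b\end{smallmatrix}\right)$, on which $\SL(\Z)$ acts by conjugation.
We have $A^2=d$, and the integral matrix $\omega=(d+A)/2$ generates a copy of the ring of integers of $\Q(\sqrt d)$.
For a pair of forms with invariant~$n$, we have $AA'+A'A=2d-4n$.
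It follows that $J=\omega\omega'-\omega'\omega$ satisfies
\[
J^2=-m,\qquad JA=-AJ,\qquad dA'=(d-2n)A+2AJ.
\]
So $M_2(\Q)$ is the quaternion algebra $(d,-m)$, and $N(n)=0$ unless all the Hilbert symbols equal~$1$.
By the Skolem--Noether theorem, any two pairs with invariant $n$ are conjugate under~$\GL(\Q)$.

Fix one pair $(\omega,\omega')$.
If $g^{-1}(\omega,\omega')g$ is another one, the lattice $g\Z^2$ is stable under $\omega$ and~$\omega'$, and its homothety class determines that pair up to~$\GL(\Z)$.
Hence $N(n)\le2\prod_p\mu_p$, where $\mu_p$ is the number of vertices of the Bruhat--Tits tree of $\GL(\Q_p)$ that are stable under both matrices.

The vertices stable under $\omega$ correspond to the fractional ideals of $\Z_p[\omega]$ modulo~$\Q_p^\times$.
They form a line, a single vertex or an edge, according to whether $\chi(p)$ is $1$, $-1$ or~$0$.
So the vertices stable under both matrices form a path, of length~$\mu_p-1$.
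If two of them are at distance~$e$, then in a suitable basis $\omega$ and $\omega'$ are upper triangular modulo~$p^e$, and $p^e$ divides $\det J=m$.
Thus $\mu_p\le1+v_p$, and in all cases $\mu_p\le w_p(n)$.
\end{proof}

We use $\Pb$ and $\Ex$ for the Haar probability on $n\in\prod_p\Z_p$.
If $p^e$ divides~$m$, then $p^{e-\nu}$ divides $n$ or $d-n$, where $\nu$ is the $p$-adic valuation of~$d$.
Therefore
\begin{equation}
\label{E:Tails}
\Pb(v_p\ge1)\le\frac2p,\qquad
\Pb(v_p\ge e)\ll\begin{cases}p^{-e}&\text{if }p\nmid d,\\ p^{1-e}&\text{if }p\mid d.\end{cases}
\end{equation}
For $p$ odd, the mean $\Ex w_p$ equals $1+\frac2{p-1}$ if $\chi(p)=1$, and $1-\frac2{p+1}$ if $\chi(p)=-1$.
If $d=pd'$ and $n=pn'$, with $p\nmid n'(n'-d')$, then $w_p(n)-1$ is the Legendre symbol of $n'(n'-d')$.
The sum of this symbol over $n'$ modulo $p$ is~$-1$, so $\Ex w_p=1+O(p^{-2})$.
In all cases $\Ex w_p\ge\frac12$, and
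\begin{equation}
\label{E:Mean}
\Ex w_p=1+\frac{2\chi(p)}p+O(p^{-2}).
\end{equation}

\subsection{Averaging}

We follow Shiu's method~\cite{Shiu} (see~\cite{Henriot} for general statements of this kind).
We give the argument because at the primes dividing $d$ our weights do not depend only on~$v_p$.

\begin{proof}[Proof of Proposition~\ref{P:Pairs}]
We may assume that $d$ is large and that $y\ge d^{1/3}$.
We have to bound the sum of $w(n)=\prod_pw_p(n)$ over $0<|n|\le y$.
Set $Y=d^{1/30}$, so that $y\ge Y^{10}$ and $|m|\le Y^{60}$.
Set also $P_0=e^{400}$ and $\gamma=1/(2P_0)$.

We first discard those $n$ for which $m$ is divisible by some $p^e>Y^\gamma$ with $e\ge2$ and $p\le Y^{1/2}$.
For each $p$ the smallest such power is at most~$Y$.
So by~\eqref{E:Tails} there are $\ll yY^{-\gamma/2}\log d$ such integers.
As $w(n)$ is at most the number of divisors of~$m$, which is $d^{o(1)}$, their contribution is $\ll y\Pi^2$.

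For the other~$n$, order the prime powers $p^{v_p}$ by increasing~$p$, and let $a$ be the largest initial product that is at most~$Y$.
Let $P$ be the smallest prime factor of $m/a$, with $P=\infty$ if there is none.
If $P>Y^{1/2}$, set $j=1$.
Otherwise define $j\ge2$ by $Y^{1/(j+1)}<P\le Y^{1/j}$.
In this second case $P^{v_P}\le Y^{1/2}$, so $a>Y^{1/2}$.
This forces $P>P_0$, for otherwise $a$ would be a product of fewer than $P_0$ factors, each at most~$Y^\gamma$.
In both cases the prime factors of $a$ are at most $Z:=Y^{1/j}$, and the primes dividing $m/a$ contribute at most $2^{60(j+1)}$ to~$w(n)$.

Fix $j$ and~$a$, and let $a^*$ be the product of the primes dividing~$a$.
The condition that these primes divide $m$ to the same powers as~$a$, and then their weights, depend only on $n$ modulo $aa^*\le Y^2$.
In each class modulo~$aa^*$, the upper bound sieve~\cite[Theorem~2.2]{HR} shows that the number of $n$ for which $m$ has no other prime factor up to $Y^{1/(j+1)}$ is
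\[
\ll\frac y{aa^*}\prod_{p\le Y^{1/(j+1)},\ p\nmid a}\Pb(v_p=0)\ \ll\ \frac y{aa^*}\prod_{p\le Z,\ p\nmid a}\Pb(v_p=0).
\]
Write $m_Z=\prod_{p\le Z}p^{v_p}$ and $w_Z=\prod_{p\le Z}w_p$.
The contribution of $(j,a)$ is therefore
\[
\ll2^{60j}\,y\ \Ex\big[w_Z\,\mathbf 1_{m_Z=a}\big].
\]
By~\eqref{E:Mean} we have $\Ex w_Z\ll j^2\Pi^2$.
So the total contribution of $j=1$ is $\ll y\Pi^2$.

For $j\ge2$ we use that $a>Y^{1/2}$.
Let $\sigma=100/\log Z$.
Since $Z>P_0$, we have $\sigma\le\frac14$, and $p^\sigma\le e^{100}$ for $p\le Z$.
By~\eqref{E:Tails},
\[
\Ex\big[w_p(p^{\sigma v_p}-1)\big]\le\sigma\log p\sum_{e\ge1}e(e+1)p^{\sigma e}\,\Pb(v_p=e)\ll\frac{\sigma\log p}p .
\]
The sum of the right-hand side over $p\le Z$ is bounded.
Hence
\[
\Ex\big[w_Z\,\mathbf 1_{m_Z>Y^{1/2}}\big]\le Y^{-\sigma/2}\,\Ex\big[w_Z\,m_Z^\sigma\big]\ll e^{-50j}\,\Ex w_Z\ll e^{-50j}j^2\,\Pi^2.
\]
Since $2^{60}<e^{50}$, the sum over $j$ converges.
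\end{proof}


\section{The volume of $\Gamma_d$ and of its sublinks}
\label{S:Proof}

Let $\Gamma$ be a sublink of $\Gamma_d$ with $k\ge1$ components, and let $\Ge$ be the set of its lifts.
We set $\eta=k\theta/(2h_d)\le\frac12$, so that we have to prove $\Vol(\Gamma)\gg\ell(\Gamma)/\log(1/\eta)$.
Note that every component has length at least~$\log d$, because $\varepsilon_d>\sqrt d$.
Note also that the geodesic of $[a,b,c]$ is a half-circle of radius $\sqrt d/(2|a|)$.

\subsection{A first bound}

\begin{lemma}
\label{L:Crude}
One has $\Vol(\Gamma)\gg\ell(\Gamma)/\log d$.
\end{lemma}

\begin{proof}
We show that every point of $\Gamma$ is $(1,4\sqrt d)$-regular.
The result then follows from Theorem~\ref{T:Regular} with $t=1$.

Condition (i) holds, because $|us|\le1/(16d)$ implies $n=0$ in~\eqref{E:Cross}.
The two squares of (ii) on which $us$ is positive meet the hyperbola.
For the two others, lift the point to a vector $g$ based in the standard fundamental domain.
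Its geodesic has a radius $R$ between $\sqrt3/2$ and~$\sqrt d/2$, and $g$ is within distance $\log(2\sqrt d)$ of the highest point.
With respect to the vector at the highest point, the translates of this geodesic by $\pm1$ have coordinates of absolute values $1/(2R+1)$ and $1/(2R-1)$, which are less than~$2$.
One of them lies in each of the quadrants where $us<0$.
Their $g$-coordinates are less than $4\sqrt d$ in absolute value.
\end{proof}

Lemma~\ref{L:Crude} proves Theorem~\ref{T:Main} if $d$ is bounded or if $\eta<d^{-1/100}$.
So we now assume that $d$ is large and that $\eta\ge d^{-1/100}$.
Since $\theta$ and $k/h_d$ are both at least~$\eta$, we get from~\eqref{E:Pi}
\begin{equation}
\label{E:Sizes}
\ell_d\gg d^{0.48},\qquad \ell(\Gamma)=2\eta\ell_d/\theta\ge\eta\ell_d.
\end{equation}

\subsection{Crossings with a fixed transversal}

Let $\mathcal K$ be the compact part of $X_\infty$ that lies at height at most~$2$.
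We cover it once and for all by finitely many embedded flow boxes $\Sigma\times[0,t_0]$, with $t_0\le1$.
We choose each transversal $\Sigma$ to be the image of a smooth family of vectors $g(x,y)$ tangent to the geodesics $(x,y)\in I\times J$, where $I$ and $J$ are disjoint compact intervals of~$\R$.
The intersections of $\Gamma$ with $\Sigma$ then correspond to the elements of $\Ge\cap(I\times J)$.

\begin{lemma}
\label{L:Crossings}
For some $T\asymp\log(1/\eta)$, one of these transversals contains a $T$-separated set of $N\gg\ell(\Gamma)/T$ points of~$\Gamma$.
\end{lemma}

\begin{proof}
The excursions of $\Gamma_d$ out of $\mathcal K$ correspond to the forms of radius $R>2$, up to translation.
Such an excursion has length at most~$2\log R$.
For a given value of~$|a|$ there are at most $2r(|a|)$ of them, where $r=1*\chi$ counts the ideals of a given norm.
For $1\le x\le d$ we have
\[
\sum_{a\le x}r(a)\ll x\Pi+d^{1/5}.
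\]
This is trivial if $x\le d^{1/10}$.
Otherwise it follows from the standard inequality $\sum_{a\le x}r(a)\ll\frac x{\log x}\sum_{a\le x}r(a)/a$~\cite[Theorem~01]{HT}.

Let $H=C_1\eta^{-2}$, and call an excursion \emph{long} if $R>H$.
By partial summation and~\eqref{E:Pi}, the total length of the long excursions is
\[
\ll\frac{\sqrt d}H\,\Pi\log H+d^{1/5}\log d\ \ll\ \frac{\log H}{\eta H}\,\ell(\Gamma)+d^{1/5}\log d.
\]
By~\eqref{E:Sizes}, this is at most $\ell(\Gamma)/2$ if $C_1$ is a large absolute constant and $d$ is large.

Set $T=\log H$, which is less than the length of a component.
Every point of $\Gamma$ outside the long excursions is within time $T+1$ of one of the transversals.
So, for one of them, the points of $\Gamma$ that are within time $T+1$ of it have total length $\gg\ell(\Gamma)$.
It remains to take a maximal $T$-separated set of intersections of $\Gamma$ with this transversal.
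\end{proof}

By~\eqref{E:Sizes}, we have $N\gg\eta^2\ell_d\gg d^{0.46}$.
We set $\rho=\ell_d^{-1/2}$.

\begin{lemma}
\label{L:Most}
At least half of these $N$ points are $(\rho,K)$-regular, for some $K\asymp\eta^{-4}$.
\end{lemma}

\begin{proof}
Let $\kappa=c_2\eta^2$ and $\lambda=C_2\eta^{-4}$, where $c_2$ is small and $C_2\ge1/c_2$ is large.
Note that $\lambda\rho$ tends to $0$ when $d$ tends to infinity.
Call $z\in\Ge\cap(I\times J)$ \emph{crowded} if another element of $\Ge$ is within distance $\kappa\rho$ of it, for the maximum norm of~$\R^2$.
Call it \emph{exposed} if one of the four open squares of side $\lambda\rho$ with a corner at $z$ contains no element of~$\Ge$.

For $z'=(x',y')$ close to $z=(x,y)$, the $g(z)$-coordinates $u$ and $s$ of $z'$ are monotone functions of $x'$ and $y'$ respectively.
Their absolute values are within a factor $C_0$ of $|x'-x|$ and $|y'-y|$, with $C_0$ absolute.
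So a point that is neither crowded nor exposed is $(\rho,K)$-regular for $K=2C_0\lambda$.

We first count the crowded points.
If $z$ is crowded by~$z'$, then $|u|,|s|\le C_0\kappa\rho$.
By~\eqref{E:Cross}, the invariant $n$ of this pair satisfies
\[
0<|n|\le2d|us|\le y_0:=2d(C_0\kappa\rho)^2.
\]
Conversely, fix a pair of geodesics with such an invariant~$n$.
The vectors tangent to the first one for which both coordinates of the second one are at most $C_0\kappa\rho$ form an interval of length at most $\log(y_0/|n|)$.
This interval crosses the lifts of $\Sigma$ at most $1+t_0^{-1}\log(y_0/|n|)$ times.
This bounds the number of crowded points that the $\SL(\Z)$-orbit of the pair accounts for.
By Proposition~\ref{P:Pairs} and~\eqref{E:Pi}, the number of crowded points is
\[
\ll S(y_0)+\int_1^{y_0}S(y)\frac{dy}y\ \ll\ \big(y_0+d^{1/3}\log d\big)\Pi^2\ \ll\ \frac{\kappa^2}{\theta^2}\,\ell_d+d^{1/3}\log^3d.
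\]
Since $\kappa^2/\theta^2\le c_2^2\eta^2$, this is at most $N/4$ if $c_2$ is a small absolute constant and $d$ is large.

We now count the points that are exposed but not crowded.
By symmetry we only consider those whose upper right square is empty.
Cover $I\times J$ by $O((\lambda\rho)^{-2})$ squares of side~$\lambda\rho/2$.
In one of these, order the points under consideration by increasing~$x$.
Then $y$ decreases, so $x-y$ increases by more than $\kappa\rho$ from each point to the next.
Hence this square contains at most $1+\lambda/\kappa$ of them.
The total is
\[
\ll\frac1{\kappa\lambda\rho^2}=\frac{\eta^2\ell_d}{c_2C_2},
\]
which is at most $N/4$ if $C_2$ is a large absolute constant.
\end{proof}

We can now conclude.

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Apply Theorem~\ref{T:Regular} to the points given by Lemma~\ref{L:Most}, with $t=T$.
Since $\log K\asymp T$, we obtain $\Vol(\Gamma)\gg N\gg\ell(\Gamma)/\log(1/\eta)$.
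\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Linear}]
The upper bounds are those of~\cite{BePS}.
By the theorem of Landau and Page~\cite[Chapter~11]{MV}, there is $c_0\in(0,1)$ such that, for every~$D$, at most one fundamental discriminant $d\le D$ has $\beta_d>1-c_0/\log D$.
So at most one $d$ in $[\sqrt D,D]$ has $\theta_d<c_0/2$.
These discriminants form the exceptional set, which therefore has $O(\log\log D)$ elements up to~$D$.
It is empty if $\beta_d\le\frac12$ for all~$d$.
Outside it, the lower bounds are the cases $k=h_d$ and $k=1$ of Theorem~\ref{T:Main}.
The last assertion follows from Lemma~\ref{L:Crude} and from Siegel's theorem, which gives $\ell_d=d^{1/2+o(1)}$.
\end{proof}


\section{Concluding remarks}
\label{S:Questions}

\subsection{The slope}

Our constant is very small, whereas the volumes computed in~\cite{BrPS} lie close to a straight line.
The only information we use on the local distribution of the strands is an upper bound for the number of close pairs.
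An asymptotic formula presumably requires their full local statistics.

\begin{question}
Does $\Vol(\Gamma_d)/\ell_d$ converge when $d$ tends to infinity?
\end{question}

\subsection{Siegel zeros}

The number $\theta_d$ enters the proof only through~\eqref{E:Pi}, where the Euler product given by the sieve is compared with~$L(1,\chi_d)$.
We do not know whether this is a feature of the problem or of the method.

\begin{question}
Can one prove that $\Vol(\Gamma_d)\gg\ell_d$ for all $d$ without first excluding Siegel zeros?
\end{question}

\subsection{Other triangle groups}

The proof of Theorem~\ref{T:Regular} applies without change to every compact hyperbolic sphere with three cone points.
Some of these orbifolds, such as the one of type $(2,3,7)$, are arithmetic, and their closed geodesics come in packets indexed by quadratic orders over a totally real field.

\begin{question}
Do these packets have a volume comparable to their length?
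\end{question}


\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{Ideal triangulations of pseudo-Anosov mapping tori}, Contemp. Math. 560 (2011), 1--17.

\bibitem{Behrstock} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem{BePS} M. Bergeron, T. Pinsky and L. Silberman, \emph{An upper bound for the volumes of complements of periodic geodesics}, Int. Math. Res. Not. (2019); arXiv:1412.2446.

\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).

\bibitem{BRS} J. Bourgain, Z. Rudnick and P. Sarnak, \emph{Spatial statistics for lattice points on the sphere I: individual results}, Bull. Iranian Math. Soc. 43 (2017).

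\bibitem{BrPS} A. Brandts, T. Pinsky and L. Silberman, \emph{Volumes of hyperbolic three-manifolds associated to modular links}, Symmetry 11 (2019); arXiv:1705.04760.

\bibitem{CKMV} T. Cremaschi, Y. Krifka, D. Mart\'inez-Granado and F. Vargas Pallete, \emph{Volume bounds for the canonical lift complement of a random geodesic}, arXiv:2108.08419.

\bibitem{Dehornoy} P. Dehornoy, \emph{Which geodesic flows are left-handed?}, Groups Geom. Dyn. 11 (2017); arXiv:1501.02909.

\bibitem{DP} P. Dehornoy and T. Pinsky, \emph{Coding of geodesics and Lorenz-like templates for some geodesic flows}, Ergodic Theory Dynam. Systems 38 (2018); arXiv:1411.6857.

\bibitem{Duke} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988), 73--90.

\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012).

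\bibitem{FH} P. Foulon and B. Hasselblatt, \emph{Contact Anosov flows on hyperbolic 3-manifolds}, Geom. Topol. 17 (2013).

\bibitem{Fried} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983), 299--303.

\bibitem{FPS} R. Frigerio, M. B. Pozzetti and A. Sisto, \emph{Extending higher-dimensional quasi-cocycles}, J. Topol. 8 (2015).

\bibitem{FS} D. Futer and S. Schleimer, \emph{Cusp geometry of fibered 3-manifolds}, Amer. J. Math. 136 (2014).

\bibitem{Ghys} \'E. Ghys, \emph{Knots and dynamics}, Proc. International Congress of Mathematicians (Madrid, 2006), vol.~I, 247--277.

\bibitem{GhysLeft} \'E. Ghys, \emph{Right-handed vector fields \& the R\"ossler attractor}, Japan. J. Math. 4 (2009), 47--61.

\bibitem{Gueritaud} F. Gu\'eritaud, \emph{Veering triangulations and Cannon--Thurston maps}, J. Topol. 9 (2016).

\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

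\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.

\bibitem{Henriot} K. Henriot, \emph{Nair--Tenenbaum bounds uniform with respect to the discriminant}, Math. Proc. Cambridge Philos. Soc. 152 (2012).

\bibitem{HIR} C. O. Y. Hui, D. Ibarra and J. A. Rodr\'iguez-Migueles, \emph{A lower bound for the volumes of modular link complements}, arXiv:2402.00400.

\bibitem{MV} H. L. Montgomery and R. C. Vaughan, \emph{Multiplicative number theory I. Classical theory}, Cambridge University Press, 2007.

\bibitem{RM} J. A. Rodr\'iguez-Migueles, \emph{A lower bound for the volumes of complements of periodic geodesics}, arXiv:1711.10757.

\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980), 161--170.

\bibitem{Thurston} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, lecture notes, Princeton University, 1979.

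\end{thebibliography}

\end{document}
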